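\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\dive}{div}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bx}{\boldsymbol{x}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Viscous Gaseous Stars]{Critical Global Existence and Finite-Time Implosion for Viscous Gaseous Stars in a Physical Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spherically symmetric motion of a self-gravitating polytropic gas in a physical vacuum, with Bresch--Desjardins viscosities proportional to $\rho^\delta$. Wang, Zhang and Zhu proved that classical solutions with large data are global when $\frac{13}{18}<\delta<1$ and the adiabatic exponent satisfies $\frac43<\gamma<6\delta-3$. We extend their theorem to the energy-critical exponent $\gamma=6\delta-3$. We then show that an upper bound on $\gamma$ is necessary: for every sufficiently large $\gamma$, there are smooth data for which the central density becomes infinite in finite time. The singularity is modelled on a smooth, exactly self-similar solution of the compressible Navier--Stokes equations, which we construct by shooting.
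\end{abstract}
\maketitle

\section{Introduction}

Let a viscous gas, held together by its own gravity, fill a moving region $\Omega(t)\subset\RR^3$ with vacuum outside. Its density $\rho$ and velocity $\bu$ solve the vacuum free boundary problem (\textbf{VFBP}) for the Navier--Stokes--Poisson system:
\begin{equation}\label{vfbp}
\begin{cases}
\rho_t+\dive(\rho\bu)=0,\quad \rho>0&\text{in }\Omega(t),\\
(\rho\bu)_t+\dive(\rho\bu\otimes\bu)+\nabla P+\rho\nabla\Psi=\dive\mathbb T&\text{in }\Omega(t),\\
\rho=0,\quad \mathcal V=\bu\cdot\boldsymbol n&\text{on }\partial\Omega(t),\\
(\rho,\bu)|_{t=0}=(\rho_0,\bu_0)&\text{in }\Omega(0)=B_1 .
\end{cases}
\end{equation}
Here $\mathcal V$ is the normal speed of the boundary, $\Psi=-G|\bx|^{-1}*\rho$, and
\[
P=A\rho^\gamma,\qquad \mathbb T=\kappa\rho^\delta\Big(\tfrac12\big(\nabla\bu+(\nabla\bu)^\top\big)+(\delta-1)\dive\bu\,\mathbb I_3\Big).
\]
The constants $A,\kappa,G$ are positive, $\gamma>\frac43$, and $\frac23<\delta<1$. The viscosities obey the Bresch--Desjardins (BD) relation \cite{BD}, and $\delta>\frac23$ says that the bulk viscosity is positive. The vacuum is \emph{physical}: $\rho_0^{\gamma-1}$ is comparable to the distance to $\partial B_1$.

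We ask whether every smooth spherically symmetric solution of \eqref{vfbp} is global. For $\delta>\frac{13}{18}$, we show that the answer is yes up to and including $\gamma=6\delta-3$, and no for all large $\gamma$.

\subsection{Background of the problem}
For inviscid gases in a physical vacuum, the local theory is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. For viscous stars, Jang \cite{Jang} constructed local strong solutions, and Luo--Xin--Zeng \cite{LXZ} obtained global ones near the Lane--Emden equilibria. Large data were treated by Chen--Zhang--Zhu \cite{CZZ} for $\delta=1$, $G=0$ and $\frac43<\gamma<3$. Wang--Zhang--Zhu proved that \eqref{vfbp} has local classical solutions for all $\gamma>\frac43$ \cite{WZZloc}, and that these are global \cite{WZZ} when
\begin{equation}\label{old}
\tfrac{13}{18}<\delta<1,\qquad \tfrac43<\gamma<6\delta-3 .
\end{equation}
Cao--Li--Zhu \cite{CLZ} obtained the same range for stars with vacuum at infinity.

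The number $6\delta-3$ comes from scaling. Put
\begin{equation}\label{exps}
b=\frac1{\gamma-\delta},\qquad \alpha=\frac{1+(1-\delta)b}{2}.
\end{equation}
When $G=0$, the equations are invariant under $(\rho,\bu)\mapsto(\Lambda^b\rho,\Lambda^{1-\alpha}\bu)(\Lambda t,\Lambda^\alpha\bx)$, which multiplies the energy by $\Lambda^{b(6\delta-3-\gamma)/2}$. Thus \eqref{old} is the energy-subcritical range. On fixed domains and without gravity, the critical exponent is covered by Lei--Liang \cite{LL} and Huang--Meng \cite{HM}; see also Fan--Huang--Lei \cite{FHL} for $\delta>2$.

In the opposite direction, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} found imploding solutions for constant viscosities and certain $\gamma<1+\frac2{\sqrt3}$; further exponents were reached in \cite{BCG,SWWZ}. Chen--Liu--Zhu \cite{ChLZ} extended this to viscosities proportional to $\rho^\delta$ with $\delta<\delta^*(\gamma)<\frac12$. In these works the profile solves the Euler equations and the viscosity is a lower-order term. Backward self-similar solutions of the heat-conducting viscous system were investigated by Germain--Iwabuchi--L\'eger \cite{GIL}. We know of no earlier implosion for BD viscosities with $\delta>\frac23$.

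\subsection{Lagrangian reformulation of \textbf{VFBP} in spherical coordinates}
We use the setting of \cite{WZZloc,WZZ}, where $\kappa$ is written $2a_1$. Let $x=|\bx|$ and $\bu=u(t,x)\bx/x$. Let $\eta(t,r)$ be the radius at time $t$ of the shell starting from $r\in[0,1]$, and put
\[
U=u(t,\eta),\qquad \varrho=\rho(t,\eta)=\frac{r^2\rho_0}{\eta^2\eta_r},\qquad D_\eta=\frac{\partial_r}{\eta_r},\qquad \Psi_x=\frac{4\pi G}{\eta^2}\int_0^r\hat r^2\rho_0\dd\hat r .
\]
Then \eqref{vfbp} becomes
\begin{equation}\label{lag}
r^2\rho_0(U_t+\Psi_x)=(\eta^2\Sigma_1)_r-2\eta\eta_r\Sigma_2,\qquad \eta_t=U,\qquad (U,\eta)|_{t=0}=(u_0,r),
\end{equation}
with the radial and tangential stresses
\[
\Sigma_1=\kappa\varrho^\delta\Big(\delta D_\eta U-2(1-\delta)\frac U\eta\Big)-A\varrho^\gamma,\qquad
\Sigma_2=\kappa\varrho^\delta\Big((2\delta-1)\frac U\eta-(1-\delta)D_\eta U\Big)-A\varrho^\gamma .
\]

\subsection{Main results}
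Set $\sD_\eta g=(D_\eta g,g/\eta)$, $\sD_\eta^2g=D_\eta\sD_\eta g$, $\sD_\eta^3g=(D_\eta\sD^2_\eta g,\sD_\eta^2g/\eta)$ and $\sD_\eta^4g=D_\eta\sD_\eta^3g$. Fix $0<\varepsilon_0<\min\{\frac{3\gamma-4}{2(\gamma-1)},\frac{1-\delta}{\gamma-1},\frac1{100}\}$ and put $\iota=(\frac32-\varepsilon_0)(\gamma-1)$. Let $\zeta$ be a decreasing cut-off, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac58,1]$. The energy and dissipation of \cite{WZZ} are equivalent to
\begin{align*}
\mathcal E&=\big\|\zeta r(U,U_t,\sD_\eta U,\sD_\eta U_t,\sD_\eta^2U,\sD_\eta^3U)\big\|_{L^2(0,1)}^2\\
&\quad+\big\|\big(\rho_0^{1/2}(U,U_t),\ \rho_0^{\delta/2}(D_\eta U,D_\eta U_t),\ \rho_0^\iota(D_\eta^2U,D_\eta^3U)\big)\big\|^2_{L^2(\frac12,1)},\\
\mathcal D&=\big\|\zeta r(U_{tt},\sD_\eta^2U_t,\sD_\eta^4U)\big\|_{L^2(0,1)}^2+\big\|\big(\rho_0^{1/2}U_{tt},\ \rho_0^\iota(D_\eta^2U_t,D_\eta^4U)\big)\big\|^2_{L^2(\frac12,1)} .
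\end{align*}
We call spherically symmetric data \emph{admissible} if
\[
\rho_0^{\gamma-1}\in H^3(B_1),\qquad \rho_0^{\gamma-1}\sim1-r,\qquad \mathcal E(0)<\infty .
\]
Classical solutions are understood as in \cite[Definition 1.1]{WZZ}. In particular, $U_r$, $U/r$, $\eta_r$ and $\eta/r$ are continuous on $[0,T]\times[0,1]$, and the last two are positive. By \cite[Theorem 1.1]{WZZloc}, admissible data generate a unique classical solution on some interval $[0,T]$, with $\mathcal E+t\mathcal D\in L^\infty(0,T)$ and $\mathcal D\in L^1(0,T)$. The \emph{life span} $\overline T$ is the supremum of such $T$.

\begin{Theorem}\label{thm-global}
Let $\frac{13}{18}<\delta<1$ and $\frac43<\gamma\le6\delta-3$. Then $\overline T=\infty$ for all admissible data.
\end{Theorem}

The next two theorems are the principal results of the paper.

\begin{Theorem}\label{thm-profile}
There is an absolute constant $\gamma_0$ with the following property. For $\frac23<\delta<1$, $\gamma\ge\gamma_0$ and $A,\kappa>0$, there are smooth even functions $\bar Q>0$ and $\bar\omega$ such that
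\begin{equation}\label{ss}
\rho=\frac{\bar Q(y)}{(T-t)^b},\qquad \bu=-\frac{\bar\omega(y)}{T-t}\,\bx,\qquad y=\frac{|\bx|}{(T-t)^\alpha},
\end{equation}
solves the mass and momentum equations in \eqref{vfbp} with $G=0$ on $(-\infty,T)\times\RR^3$. Moreover, $\sup\bar\omega<\alpha$ and, as $y\to\infty$, $\bar\omega=O(y^{-1/\alpha})$ and $y^{b/\alpha}\bar Q$ has a finite positive limit.
\end{Theorem}

\begin{Theorem}\label{thm-blow}
Let $\frac23<\delta<1$, $\gamma\ge\gamma_0$ and $A,\kappa,G>0$. For every small $T>0$ there are admissible data, with $\rho_0^{\gamma-1}\in C^\infty(\overline{B_1})$ and $\bu_0\in C_{\mathrm c}^\infty(B_1)$, such that $\overline T\le T$.

If $\delta>\frac{13}{18}$, the data can be chosen so that $\overline T=T$ and, as $t\uparrow T$,
\begin{equation}\label{conv}
(T-t)^b\rho\big(t,(T-t)^\alpha y\big)\to\bar Q(y),\qquad (T-t)^{1-\alpha}u\big(t,(T-t)^\alpha y\big)\to-y\bar\omega(y)
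\end{equation}
locally uniformly in $y$. In particular, $\rho(t,0)\sim(T-t)^{-1/(\gamma-\delta)}$.
\end{Theorem}

\begin{Remark}
Theorem \ref{thm-global} and the second part of Theorem \ref{thm-blow} use the higher-order estimates of \cite{WZZ}, in the form of Proposition \ref{prop-wzz} below. Theorem \ref{thm-profile} and the failure of global existence do not depend on those estimates.
\end{Remark}

\begin{Remark}
The range $6\delta-3<\gamma<\gamma_0$ is not settled here, and our proof gives a very large $\gamma_0$. Remark \ref{rem-liouville} shows that, in the supercritical range, a profile as in Theorem \ref{thm-profile} can exist only if $\gamma\ge3+4\delta+4\sqrt{2\delta}$.
\end{Remark}

In \S\ref{s2} we fix notation and explain the method. Theorem \ref{thm-global} is proved in \S\ref{s3} and Theorem \ref{thm-profile} in \S\ref{s4}. In \S\ref{s5} we estimate solutions of \eqref{vfbp} near the profile, and in \S\ref{s6} we prove Theorem \ref{thm-blow}. Appendix \ref{app} contains two standard lemmas.

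\section{Notations and Main Strategies}\label{s2}

\subsection{Notations}
We identify functions of $(t,x)$ and of $(t,r)$ through $x=\eta(t,r)$, and write $\mathrm dm=\rho x^2\dd x=r^2\rho_0\dd r$. We put $\jy=(1+y^2)^{1/2}$ and $g_-=\max\{-g,0\}$. The radial Laplacian of $\RR^5$ is $\Delta_5=\partial_y^2+\frac4y\partial_y$. The notation $g\sim h$ means that $g/h$ lies between two positive constants.

Define
\[
\nu(\rho)=\kappa\delta\rho^{\delta-1},\qquad F(\rho)=\frac{A\gamma}{\kappa\delta}\rho^{\gamma-\delta},\qquad V=u+\nu\frac{\rho_x}\rho .
\]
The function $V$ is the BD effective velocity. Given the continuity equation, the momentum equation is equivalent to either of
\begin{align}
u_t+uu_x&=\nu\Big(u_x+\frac{2u}x\Big)_x+(V-u)\Big(\delta u_x-2(1-\delta)\frac ux-F\Big)-\Psi_x,\label{ueq}\\
V_t+uV_x&=F\,(u-V)-\Psi_x\label{Veq}
\end{align}
(see \cite[Proposition 3.1]{WZZ}). Since $\delta>\frac23$ and $\gamma>\frac43$, the usual energy estimate \cite[Lemma 3.1]{WZZ} holds:
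\begin{equation}\label{energy}
\int(u^2+\rho^{\gamma-1})\dd m+\int_0^tD_0\dd t'\le C,\qquad D_0=\int\rho^\delta(x^2u_x^2+u^2)\dd x .
\end{equation}
Here $C$ depends only on the parameters and on bounds for the mass and the initial kinetic and internal energies.

For $T>0$, the self-similar variables are $\tau=-\log(T-t)$, $y=e^{\alpha\tau}x$, and
\[
\rho=e^{b\tau}Q(\tau,y),\qquad u=-xe^\tau\omega(\tau,y),\qquad V=-xe^\tau v(\tau,y).
\]
In these variables $\nu$ and $F$ stand for $\nu(Q)$ and $F(Q)$. Put $W=\alpha-\omega$ and $\mathrm D_\tau=\partial_\tau+Wy\partial_y$. The equations become
\begin{equation}\label{sseq}
\begin{aligned}
&\mathrm D_\tau\log Q=3\omega+y\omega_y-b,\qquad\qquad \nu_y=-(1-\delta)y(\omega-v),\\
&\mathrm D_\tau\omega+(1-\omega)\omega=\nu\Delta_5\omega+(\omega-v)\big(\delta y\omega_y+(3\delta-2)\omega+F\big)+\mathfrak g,\\
&\mathrm D_\tau v+(1-\omega)v=F\,(\omega-v)+\mathfrak g,
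\end{aligned}
\end{equation}
where $\mathfrak g=4\pi Ge^{-(2-b)\tau}\int_0^1Q(\tau,sy)s^2\dd s$.

\subsection{Main strategies}
\subsubsection{The critical exponent}
At $\gamma=6\delta-3$, the pressure term in the fourth-moment estimate is bounded by the fourth moment itself times the integrable function $D_0$. This Gr\"onwall structure is taken from Huang--Meng \cite[Lemma 3.1]{HM}. We adapt it to gravity and to the vacuum boundary, where $V$ is unbounded.

\subsubsection{The profile}
For large $\gamma$ the compressed gas behaves like a liquid. Our profile is a viscous counterpart of the collapse of a cavity in a liquid, studied by Rayleigh \cite{Ray} and Hunter \cite{Hun}. We shoot from the center, with the central density as parameter. If it is very small, a dense shell forms, and beyond the shell the solution enters a region of uncontrolled rarefaction. For a certain larger value, the density has a maximum and then a minimum. The profile lies between these two behaviors.

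\subsubsection{Passage to the star}
Gravity is exponentially small in \eqref{sseq}, so it remains to place the profile inside a star of finite mass. We follow the scheme of \cite{MRRS}: the linearized flow has finitely many non-decaying directions, and Brouwer's theorem selects the data. The second relation in \eqref{sseq} is linear in $(\nu,\omega,v)$. This lets us work with one parabolic and one transport equation, in a weighted supremum norm.

\section{Global Existence at the Critical Exponent}\label{s3}

In this section $\frac{13}{18}<\delta<1$, $\gamma>\frac43$, and $T\le\overline T$ is finite. Constants may depend on $T$ and on the data. Put
\[
p_*=\frac{\delta(2\delta-1)+\sqrt{\delta(2\delta-1)(3\delta-2)}}{(1-\delta)^2}>7,\qquad
D_{p}=\int\rho^\delta|u|^{p-2}(x^2u_x^2+u^2)\dd x\quad(p\ge2).
\]

\begin{Proposition}[\cite{WZZ}]\label{prop-wzz}
The following statements hold on $[0,T)$.
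\begin{enumerate}
\item[(i)] $\varrho\le C$ for $r\ge\frac12$, $\ \eta\varrho^{2\delta-1}\le C$ for $r\le\frac12$, and $\int_0^T\|\Psi_x\|_\infty\dd t\le C$.
\item[(ii)] For $2\le p<p_*$,
\begin{equation}\label{up}
\frac{\mathrm d}{\mathrm dt}\int|u|^p\dd m+c_pD_p\le C\int\rho^{2\gamma-\delta}|u|^{p-2}x^2\dd x+C\|\Psi_x\|_\infty\int|u|^{p-1}\dd m .
\end{equation}
\item[(iii)] Suppose that $\varrho$ is bounded and that, for each $p\in[2,p_*)$,
\begin{equation}\label{moments}
\sup_{t<T}\int(|u|^p+\zeta|V|^p)\dd m+\int_0^TD_p\dd t<\infty .
\end{equation}
Then $\overline T>T$.
\end{enumerate}
\end{Proposition}

Parts (i) and (ii) are Lemmas 3.3--3.5 of \cite{WZZ}, together with Steps 1--2 in the proof of Lemma 3.7 there. Part (iii) is what Lemma 3.12 and \S\S4--6 of \cite{WZZ} prove. The inequality $\gamma<6\delta-3$ is a standing assumption in that paper, but it is used only to derive \eqref{moments} (Lemma 3.6) and, from it, the bound on $\varrho$ (Lemma 3.11). These are the two hypotheses of (iii).

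\begin{Lemma}\label{criterion}
If $\varrho$ is bounded on $[0,T)\times[0,1]$, then $\overline T>T$.
\end{Lemma}
\begin{proof}
Now $\Psi_x$ is bounded and $\rho^{2\gamma-\delta}\le C\rho$. So \eqref{up} and Gr\"onwall's inequality bound the terms of \eqref{moments} that involve $u$. By \eqref{Veq},
\[
|V(t,r)|\le|V(0,r)|+C\int_0^t(1+|U(t',r)|)\dd t',
\]
and $V(0,\cdot)$ is bounded on the support of $\zeta$. Minkowski's inequality gives the rest of \eqref{moments}, and Proposition \ref{prop-wzz}(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
By \cite[Theorem 1.1]{WZZ}, we may assume $\gamma=6\delta-3$. Suppose that $T=\overline T<\infty$. For a small constant $\epsilon>0$, let
\[
B(t)=\max\varrho(t,\cdot),\qquad Y(t)=1+\int u^4\dd m+\epsilon\int_{r\le1/2}V^4\dd m .
\]

\textbf{1.} We claim that $B^{6\delta-4}\le CY$. If $B$ is large, Proposition \ref{prop-wzz}(i) gives an interval $[x_1,x_2]\subset\{r\le\frac12\}$ with $\rho(x_1)=B$, $\rho(x_2)=B/2$ and $x_2\le CB^{1-2\delta}$. Since $\kappa(\rho^\delta)_x=\rho(V-u)$, H\"older's inequality yields
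\[
cB^\delta\le\int_{x_1}^{x_2}\rho|V-u|\dd x\le CB^{3/4}Y^{1/4}\Big(\int_0^{x_2}x^{-2/3}\dd x\Big)^{3/4}\le CB^{(4-2\delta)/4}Y^{1/4}.
\]
This proves the claim.

\textbf{2.} On $\{r\le\frac12\}$ we have $x^2\rho^{\gamma+1-2\delta}=(x\rho^{2\delta-1})^2\le C$, and hence $x^2\rho^{2\gamma-2\delta}\le CB^{6\delta-4}$. By \eqref{energy} and Step 1,
\[
\int\rho^{2\gamma-\delta}u^2x^2\dd x\le C+CB^{6\delta-4}D_0\le C(1+D_0)Y .
\]
By \eqref{Veq} and the inequality $4V^3(u-V)\le u^4$,
\[
\frac{\mathrm d}{\mathrm dt}\int_{r\le1/2}V^4\dd m\le\int_{r\le1/2}\big(Fu^4+4\|\Psi_x\|_\infty|V|^3\big)\dd m,\qquad \int_{r\le1/2}Fu^4\dd m\le C_1D_4 .
\]
Choose $\epsilon=c_4/C_1$ and add \eqref{up} with $p=4$. This gives $Y'\le C(1+D_0+\|\Psi_x\|_\infty)Y$. The coefficient is integrable on $[0,T)$, so $Y$ and $B$ are bounded. This contradicts Lemma \ref{criterion}.
\end{proof}

\section{Construction of the Self-Similar Profile}\label{s4}

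In \S\S\ref{s41}--\ref{s43}, the constants $c,C$ are absolute, and $b$ is assumed small in terms of all the absolute constants that are chosen. The symbol $o(1)$ refers to $b\to0$, uniformly in $\delta\in(\frac23,1)$. Note that $\frac12<\alpha<\frac12+b$ and $\gamma b=1+\delta b$.

\subsection{The profile equations}\label{s41}
Consider stationary solutions of \eqref{sseq} with $\mathfrak g=0$. Let a dot denote differentiation in $s=\log y+\mathrm{const}$, and put $R=y^2/\nu$ and $\xi=yQ_y/Q$. In the region $W=\alpha-\omega>0$, the equations are equivalent to
\begin{equation}\label{ode}
\begin{aligned}
\dot\omega&=b-3\omega+W\xi, &\qquad W\dot v&=-(1-\omega)v+F\,(\omega-v),\\
\dot R&=\big(2+(1-\delta)\xi\big)R, & \dot F&=(\gamma-\delta)\xi F,\qquad\quad \xi=R(\omega-v).
\end{aligned}
\end{equation}
For each $F_0\ge0$, this system has the equilibrium
\[
\omega=\frac b3,\qquad v=\frac{F_0\,\omega}{1-\omega+F_0},\qquad R=0,\qquad F=F_0 .
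\]
Its eigenvalues are $2$, $0$ and two negative numbers. Its unstable manifold is a smooth graph over $R$ which depends continuously on $F_0$. The \emph{orbit of $F_0$} is the branch with $R>0$, parametrized so that $Re^{-2s}\to1$ as $s\to-\infty$. Near $s=-\infty$ it is a smooth function of $e^{2s}$. If $F_0>0$, we recover $Q$ from $F=F(Q)$ and set $y^2=\nu(Q(0))e^{2s}$. The result is a stationary solution which is smooth and even at $y=0$.

Introduce
\[
p=\frac FR,\qquad q=\frac p{\gamma W},\qquad z=v-q,\qquad N(\omega)=2\omega^2-(3\alpha-1+b)\omega+\alpha b .
\]
From \eqref{ode} and \eqref{exps} we obtain
\begin{align}
\dot p&=\big((\gamma-1)\xi-2\big)p,\qquad\qquad \dot W=3\alpha-b-(3+\xi)W,\label{pW}\\
W\dot q&=F\,(\omega-v)-(1-\delta b+\omega)q,\label{qeq}\\
W\tfrac{\mathrm d}{\mathrm ds}\log(qW^\gamma)&=(3\gamma-1)\omega-2,\label{keq}\\
W\dot z&=-(1-\delta b+\omega)z+(2\omega-\delta b)v=-(1-\omega)z+(2\omega-\delta b)q,\label{zeq}\\
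W\dot\xi&=R\big[N(\omega)+(W^2-p)\xi\big]+\xi\big[(1-\delta)(b+W\xi)-\omega\big].\label{xieq}
\end{align}
The roots of $N$ are $\omega_1=b+O(b^2)$ and $\omega_2=\frac14+O(b)$. At a zero of $\xi$ we have $W\dot\xi=RN(\omega)$. If this also vanishes, then $W\ddot\xi=RN'(\omega)(b-3\omega)$, which is positive at $\omega_1$ and negative at $\omega_2$.

Initially $\xi>0$. Let $s_*$ be the first zero of $\xi$, with $s_*=\infty$ if there is none. If $s_*<\infty$, then either $\omega_1<\omega(s_*)<\omega_2$ and the zero is simple, or $\omega(s_*)=\omega_1$. After a simple first zero, $\dot\omega<b-3\omega$ as long as $\xi<0$, so $\omega$ stays below $\omega_2$. Hence \emph{a second zero, if there is one, is simple and has $\omega<\omega_1$}. While $\xi<0$, the orbit can be continued as long as $\omega$ is bounded below, because $F$ and $Re^{-2s}$ decrease and the equation for $v$ is linear.

\begin{Lemma}\label{phase1}
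Let $F_0>0$. The orbit exists for all finite $s\le s_*$, and there:
\begin{enumerate}
\item[(i)] $0<v\le\omega$, $\ \frac b3\le\omega<\alpha$, $\ \dot\omega\ge-3\omega$, $\ R$ and $F$ increase, and $R\ge3\log(3\omega/b)$;
\item[(ii)] $z(s)\le2\omega_{\max}^2/(1+\omega_{\max})$ with $\omega_{\max}=\sup_{(-\infty,s]}\omega$, and $z_-$ is nonincreasing where $\omega\ge b$;
\item[(iii)] if $s_*=\infty$, then $\liminf_{s\to\infty}\omega\le b$.
\end{enumerate}
\end{Lemma}
\begin{proof}
All of (i) except the last bound is read off from \eqref{ode}. The last bound follows from $\dot\omega\le\alpha R\omega$ and $\dot R\ge2R$.

Part (ii) follows from the first form of \eqref{zeq}, because $z\to-\infty$ as $s\to-\infty$ and
\[
\frac{(2\omega-\delta b)v}{1-\delta b+\omega}\le\frac{2\omega^2}{1+\omega}.
\]

The same equation gives $\dot z>0$ when $z\le-b$. So $q$ and $p$ are bounded above as $s$ increases. By \eqref{pW}, on bounded intervals $\int\xi$ is bounded and $W$ is bounded away from zero. Hence the orbit does not break down before $s_*$. Finally, if $s_*=\infty$ and $\omega\ge b$ for all large $s$, then $qW^\gamma\to\infty$ by \eqref{keq}, a contradiction.
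\end{proof}

For $\omega<0$, put $\Gamma(\omega)=\omega(1-\omega)(\alpha-\omega)/(3\omega-b)$. This function increases to infinity with $|\omega|$, and $\Gamma\ge\frac18$ for $\omega\le-b$.

\begin{Lemma}\label{trap}
The open set $\mathcal T=\{\omega<0,\ \dot\omega<0,\ p<\Gamma(\omega)\}$ is forward invariant, and $\xi<0$ in $\mathcal T$.
\end{Lemma}
\begin{proof}
In $\mathcal T$ we have $W\xi<3\omega-b<0$. Thus $\omega$ and $p$ decrease, and a first exit would have $\dot\omega=0$ and $\ddot\omega\ge0$. But when $\dot\omega=0$, \eqref{xieq} gives
\[
\ddot\omega=W\dot\xi=R\xi\big(\Gamma(\omega)-p\big)-(3\delta-2)\omega\xi<0 .\qedhere
\]
\end{proof}

Suppose that the first zero is simple. We say that $F_0$ is of \emph{type I} if the orbit enters $\mathcal T$ before any second zero of $\xi$, and of \emph{type II} if $\xi$ has a second zero. Both conditions are open in $F_0$. By Lemma \ref{trap}, they exclude each other.

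\subsection{Orbits of type I and type II}

\begin{Lemma}\label{simple}
There is an absolute constant $M$, with $3\log(3M)\ge6000$, such that the following holds. If $F_0>0$ and $\omega\ge Mb$ at some $s\le s_*$, then $s_*$ is finite and is a simple zero.
\end{Lemma}
\begin{proof}
\textbf{1.} Let $s_0$ be the first time at which $\omega=Mb$. Let $s'$ be the smaller of $s_*$ and the first later time at which $\omega=2b$. It is finite by Lemma \ref{phase1}(iii). Put $h=\min\{0.45,\max_{[s_0,s']}\omega\}\ge Mb$, and let $s_1$ be the last time in $[s_0,s']$ at which $\omega=h$. Then $\dot\omega(s_1)\le0$, and on $[s_1,s']$ we have $2b\le\omega\le h$ and $W\ge\frac1{20}$.

At $s_1$ we have $\omega-v\le3h/(WR)\le h/100$, by Lemma \ref{phase1}(i). Lemma \ref{phase1}(ii) gives $z(s_1)\le\frac34h$; when $h=0.45$ we use $2\alpha^2/(1+\alpha)=\frac13+o(1)$. Hence
\begin{equation}\label{start}
v(s_1)\ge0.99h,\qquad q(s_1)\ge h/5 .
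\end{equation}

\textbf{2.} On $[s_1,s']$ we have $q\le h+z_-(s_1)\le h+q(s_1)\le6q(s_1)$, so $p\le Cp(s_1)$. By \eqref{pW}, $\int_{s_1}^s\xi\le Cb(1+s-s_1)$. The equation for $\omega$ then gives
\begin{equation}\label{decay}
he^{-3(s-s_1)}\le\omega(s)\le he^{-3(s-s_1)}+Cb(1+s-s_1).
\end{equation}
On the other hand, $\dot v\ge-\frac{1-\omega}Wv$, and
\begin{equation}\label{rate}
1\le\frac{1-\omega}W\le20\quad\text{for }\omega\le0.45,\qquad\quad \frac{1-\omega}W\le\frac52\quad\text{for }\omega\le0.1 .
\end{equation}
Let $L\ge1$ be an absolute constant and suppose that $s'\ge s_1+L$. By \eqref{decay}, $\omega\le0.1$ on $[s_1+1,s_1+L]$. Therefore
\[
che^{-5L/2}\le v(s_1+L)\le\omega(s_1+L)\le h\big(e^{-3L}+C(1+L)/M\big).
\]
This is false if first $L$ and then $M$ are chosen large. Thus $s'<s_1+L$, and $\omega(s')\ge Mbe^{-3L}>2b$ for large $M$. It follows that $s'=s_*$ and $\omega(s_*)>\omega_1$.
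\end{proof}

\begin{Lemma}\label{typeI}
For all sufficiently small $F_0>0$, $\omega$ exceeds $0.45$ before $s_*$, and $F_0$ is of type I.
\end{Lemma}
\begin{proof}
\textbf{1.} For $F_0=0$ we have $F=v=z=0$, $\xi=R\omega>0$ and $\dot\omega=b+(WR-3)\omega$. If $\omega\le0.45$ throughout, the first equation of \eqref{ode} bounds $\int\xi$ on bounded intervals. Then the orbit is global, $R\to\infty$, and $\omega$ grows exponentially, which is absurd. By continuity, for small $F_0>0$ there is a time before $s_*$ at which $\omega>0.45$ and $z>-b$.

Use the notation of the preceding proof, with $h=0.45$ and $s'=s_*$. On $[s_1,s_*]$ we have $z\ge-b$, hence $q\le1$, and $R\ge\log(1/b)$. Since $0.45e^{-0.3}>\omega_2$, we have $s_*>s_1+0.1$. By \eqref{start} and \eqref{rate}, $v\ge c$ on $[s_1,s_1+0.1]$. The first form of \eqref{zeq} now gives $z(s_1+0.1)\ge c$.

\textbf{2.} Let $L'>L$ be a large and $\epsilon$ a small absolute constant. Let $s_2>s_*$ be the first time at which $\xi=0$, or $\omega=-\epsilon$, or $s=s_1+L'+1$. Since $\xi<0$ on $(s_*,s_2)$, the upper bound in \eqref{decay} persists up to $s_2$, and so does $q\le1$ by \eqref{qeq}. The second form of \eqref{zeq} and \eqref{rate} give
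\[
z(s)\ge ce^{-5(s-s_1)/2}-C(\epsilon+b)\qquad\text{on }[s_1+0.1,s_2].
\]
Choose $L'$, and then $\epsilon$, so that the right-hand side is at least $3e^{-3L'}$. A second zero of $\xi$ would have $z<v=\omega<\omega_1$. Hence $\xi(s_2)\ne0$.

Suppose that $s_2=s_1+L'+1$. The equation for $\omega$ gives $\int_{s_*}^{s_2}|\xi|\le C$, so $R\ge c\log(1/b)$ on $[s_*,s_2]$. On $[s_2-1,s_2]$ we have $\omega\le e^{-3L'}$ and $v>z\ge3e^{-3L'}$. There $\dot\omega\le1-c\log(1/b)$, which is incompatible with $\omega\ge-\epsilon$. Hence $\omega(s_2)=-\epsilon$.

\textbf{3.} Between the last zero of $\omega$ and $s_2$ we have $\dot\omega\ge W\xi\ge\xi$. At that zero, $p=\gamma Wq\le\gamma$. So \eqref{pW} gives $p\le\gamma e^{(\gamma-1)\omega}$ on this interval. The interval contains a time with $\omega\le-\epsilon/2$ and $\dot\omega<0$. At that time $p<\frac18\le\Gamma(\omega)$, so the orbit is in $\mathcal T$.
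\end{proof}

\begin{Lemma}\label{typeII}
If $F_0>0$ and $\max_{s\le s_*}\omega=Mb$, then $F_0$ is of type II.
\end{Lemma}
\begin{proof}
The first zero is simple by Lemma \ref{simple}, and $R(s_*)\ge6000$. Suppose that there is no second zero. Then $\omega$ decreases from $\omega(s_*)>0.9b$ to $0.6b$ in finite time. During this time $\omega\le v\le Mb$, and so $z\le2M^2b^2$ by \eqref{zeq}. With $\Theta=\omega/b\in[0.6,M]$, we get
\[
p=\gamma W(v-z)\ge\tfrac12\Theta-o(1),\qquad N(\omega)=b\big(\tfrac12(1-\Theta)+o(1)\big).
\]
The last term in \eqref{xieq} is nonnegative here. Hence
\[
W\dot\xi\ge R\Big[b\big(\tfrac12(1-\Theta)-o(1)\big)+\big(\tfrac12\Theta-\tfrac14-o(1)\big)|\xi|\Big].
\]
The right-hand side is positive when $\xi=-b$. So $\xi>-b$, and $R$ increases. While $0.6\le\Theta\le0.9$ we have $\dot\omega\ge-3b$, so this stage lasts at least $\frac1{10}$. During it $\dot\xi\ge Rb/25$. Thus $\xi$ increases by more than $b$, a contradiction.
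\end{proof}

\subsection{The shooting argument}\label{s43}
Let $\mathcal M$ be the set of $F_0>0$ for which $\omega>Mb$ at some $s<s_*$. It is open, and by Lemma \ref{typeI} it contains all small $F_0$.

\begin{Lemma}\label{small}
Suppose that, for some $\bar s<s_*$,
\begin{equation}\label{cond}
\sup_{s\le\bar s}\omega<Mb,\qquad \omega(\bar s)<2b,\qquad v(\bar s)>\frac b7,\qquad F(\bar s)>1 .
\end{equation}
Then $F_0\notin\overline{\mathcal M}$.
\end{Lemma}
\begin{proof}
Condition \eqref{cond} is open in $F_0$, so it suffices to prove $\omega<7b$ on $[\bar s,s_*)$. On this interval $F>1$ and $\omega\ge\frac b3$, so $v>\frac b7$ by \eqref{ode}. Suppose that $\omega$ first reaches $7b$ at $s''>\bar s$, and let $s'$ be the last earlier time with $\omega=2b$. By Lemma \ref{phase1}(ii),
\[
q(s')\ge\frac b7-2M^2b^2\ge\frac b8,\qquad q(s'')\le7b+q(s').
\]
But \eqref{keq} gives $q(s'')\ge q(s')\big(\frac{\alpha-2b}{\alpha-7b}\big)^\gamma\ge100\,q(s')$. These inequalities are incompatible.
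\end{proof}

\begin{Proposition}\label{shoot}
There is $F_0>0$ for which $\xi$ has a simple first zero, has no second zero, and the orbit never enters $\mathcal T$.
\end{Proposition}
\begin{proof}
For $F_0\ge2$, \eqref{cond} holds near $s=-\infty$. So $\mathcal M$ has a component $(0,F_1)$ with $F_1<2$. Consider the orbit of $F_1$. It has $\omega\le Mb$ for $s\le s_*$, and we claim that equality occurs somewhere. Assume not, and distinguish three cases.

If $s_*$ is a simple zero, then no nearby parameter belongs to $\mathcal M$, which is false.

If $s_*$ is finite and is not simple, then $\omega=v=\omega_1$ at $s_*$. Lemma \ref{phase1} gives $R\ge3$ and $q\ge b(1-o(1))$ there, so $F=\gamma RWq>1$. Thus \eqref{cond} holds shortly before $s_*$.

If $s_*=\infty$, Lemma \ref{phase1}(iii) provides arbitrarily large times at which $\omega<2b$ and $\dot\omega\le b$. At these times $\omega-v\le3\omega/(WR)\to0$. So eventually $v\ge\frac b4$, $q\ge\frac b5$ and $F=\gamma RWq>1$, and \eqref{cond} holds again.

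The last two cases contradict Lemma \ref{small}, and the claim follows. By Lemma \ref{simple}, the first zero is simple for all $F_0\in(0,F_1]$. By Lemmas \ref{typeI} and \ref{typeII}, both types occur in this interval. They form disjoint open sets, so some $F_0$ is of neither type.
\end{proof}

\subsection{Behavior of the profile at infinity}

\begin{proof}[Proof of Theorem \ref{thm-profile}]
Fix $\gamma_0\ge100$ so large that the preceding arguments apply for $\gamma\ge\gamma_0$. Take the orbit of Proposition \ref{shoot}. From now on, constants may depend on this orbit, and $o(1)$ refers to $s\to\infty$.

\textbf{1.} For $s>s_*$ we have $\xi<0$, $\omega<\omega_2$ and $\dot p\le-2p$. Since the orbit avoids $\mathcal T$, we have $\dot\omega\ge0$ whenever $\omega<0$ and $\Gamma(\omega)>p(s_*)$. So $\omega$ is bounded, the orbit is global, and $W\sim1$. By \eqref{pW},
\begin{equation}\label{xiL1}
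\int_s^{s'}|\xi|\le3(s'-s)+C\qquad(s_*\le s\le s').
\end{equation}
As $2-3(1-\delta)>1$, we obtain $R\ge ce^s$ and $\int_s^{s+1}|\omega-v|\le Ce^{-s}$. Since $F$ is bounded, \eqref{ode} shows that $v$ decays exponentially. Hence $\omega\in L^1(s_*,\infty)$. Together with $\dot\omega\le C$, this gives $\omega\to0$.

\textbf{2.} Integrating $\xi=(\dot\omega+3\omega-b)/W$, we see that $\log Q+\frac b\alpha s$ converges. So $y^{b/\alpha}Q$ has a positive limit, $R\sim e^{s/\alpha}$ and $F\sim e^{-s/\alpha}$. Since $\xi/R\to0$, \eqref{xieq} reads
\[
\dot\xi=R\big[b+o(1)+(\alpha+o(1))\xi\big].
\]
If $\xi\le-2b/\alpha$ at a late time, then $\xi\to-\infty$, against \eqref{xiL1}. So $\xi$ is bounded. Now $\dot v=-(\frac1\alpha+O(|\omega|))v+O(e^{-2s/\alpha})$. Hence $Rv$ is bounded, and so is $R\omega=Rv+\xi$.

\textbf{3.} We also need bounds on derivatives. The vector $Z=(R^{-1},Rv,RF)$ is bounded. By \eqref{ode} and \eqref{xieq},
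\[
\dot Z=\mathcal G(Z,\xi),\qquad R^{-1}\dot\xi=\mathcal H(Z,\xi),
\]
where $\mathcal G,\mathcal H$ are smooth and $\mathcal H=b+\alpha\xi$ when $R^{-1}=0$. Suppose that the derivatives of $\xi$ of order less than $j$ are bounded. Then those of $Z$ of order at most $j$ are bounded, and differentiating $j$ times gives
\[
R^{-1}\xi^{(j+1)}=(\alpha+o(1))\xi^{(j)}+O(1).
\]
If $|\xi^{(j)}|$ were large at a late time, it would keep increasing, and $\xi^{(j-1)}$ would be unbounded. By induction, all derivatives of $\xi$ and $Z$ are bounded. Denoting this solution by bars, we have for all $j\ge0$
\begin{equation}\label{symbol}
\begin{gathered}
|\partial_y^j(\bar\omega,\bar v,\bar F)|\le C_j\jy^{-\frac1\alpha-j},\qquad |\partial_y^j\bar Q|\le C_j\bar Q\jy^{-j},\\
\bar Q\sim\jy^{-\frac b\alpha},\qquad\bar\nu\sim\jy^{2-\frac1\alpha},\qquad \bar W\sim1 .
\end{gathered}
\end{equation}
This proves the theorem.
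\end{proof}

\begin{Remark}\label{rem-liouville}
The polynomial $N$ has no real root when $|\gamma-3-4\delta|<4\sqrt{2\delta}$. This covers $\max\{\frac43,6\delta-3\}<\gamma<3+4\delta+4\sqrt{2\delta}$. In that range, a smooth solution of the form \eqref{ss} has $W>0$ by \eqref{pW}, and $\xi>0$ near the origin. By \eqref{xieq}, $\xi$ never vanishes. So its density increases with $y$ and cannot decay.
\end{Remark}

\section{Uniform Estimates near the Profile}\label{s5}

Fix $\delta\in(\frac23,1)$, $\gamma\ge\gamma_0$ and the profile. Constants may depend on these and on $A,\kappa,G$, but not on the small number $T$. Put $\tau_0=-\log T$.

\subsection{The linearized flow}
For a solution of \eqref{sseq}, let $\hat\phi=\omega-\bar\omega$, $\hat\psi=v-\bar v$, $\hat n=\nu-\bar\nu$ and $H=W-\delta(\omega-v)$. Then
\begin{equation}\label{pert}
\begin{aligned}
\partial_\tau\hat\phi&=\nu\Delta_5\hat\phi-Hy\hat\phi_y-\hat\phi+S_1,&\quad S_1&=c_{11}\hat\phi+c_{12}\hat\psi+c_{13}\hat n+\mathfrak g,\\
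\partial_\tau\hat\psi&=-Wy\hat\psi_y-(1-\omega+F)\hat\psi+S_2,& S_2&=c_{21}\hat\phi+c_{23}\hat n+\mathfrak g,\\
\partial_\tau\hat n|_{y=0}&=-3(1-\delta)(\nu\hat\phi)|_{y=0},&\hat n_y&=-(1-\delta)y(\hat\phi-\hat\psi),
\end{aligned}
\end{equation}
where
\begin{gather*}
c_{12}=-\delta y\bar\omega_y-(3\delta-2)\omega-F,\qquad c_{11}=y\bar\omega_y-c_{12}+\omega+\bar\omega+(3\delta-2)(\bar\omega-\bar v),\\
c_{21}=y\bar v_y+\bar v+F,\qquad c_{23}=(\bar\omega-\bar v)\frac{F-\bar F}{\nu-\bar\nu},\qquad c_{13}=\Delta_5\bar\omega+c_{23}.
\end{gather*}
The quotient is smooth because $F$ is a multiple of a power of $\nu$. Let $\bar c_{ij}$ and $\bar H$ be the values at the profile. By \eqref{symbol}, $\bar c_{i3}=O(\jy^{-3})$, while $\bar H-\alpha$ and the other $\bar c_{ij}$ are $O(\jy^{-1})$.

Let $X$ be the space of continuous $\phi$ on $[0,\infty)$ with $\jy\phi\to0$ at infinity, normed by $\sup\jy|\phi|$. For $f=(\phi,\psi,n_0)\in\cX=X\times X\times\RR$, define
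\[
n[f](y)=n_0-(1-\delta)\int_0^yy'(\phi-\psi)\dd y' ,
\]
so that $|n[f]|\le C\jy\|f\|$. Let $\partial_\tau f=\mathcal Lf$ be the linearization of \eqref{pert}: the coefficients are evaluated at the profile, $\mathfrak g$ is dropped, and $\hat n$ is replaced by $n[f]$.

\begin{Lemma}\label{linear}
The operator $\mathcal L$ generates a strongly continuous semigroup on $\cX$. There are $0<\sigma<\sigma'<1-\alpha$, a projection $\Pi$ of finite rank commuting with the semigroup, and an inner product on $\Pi\cX$ with norm $|\cdot|$, such that
\[
\|e^{\tau\mathcal L}(1-\Pi)\|\le Ce^{-\sigma'\tau},\qquad \langle(\mathcal L+\sigma)h,h\rangle\ge c|h|^2\quad(h\in\Pi\cX).
\]
There is also a linear map $E:\Pi\cX\to\cX$ with $\Pi E=\mathrm{Id}$ such that, for $f$ in its range, $\phi$, $\psi$ and $n[f]$ are smooth, even and compactly supported.
\end{Lemma}
\begin{proof}
\textbf{1.} Write $\mathcal L=\mathcal L_0+\mathcal B$, where $\mathcal L_0=\mathrm{diag}(L_1,L_2,-1)$ and
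\[
L_1=\bar\nu\Delta_5-\bar Hy\partial_y-1-M_1\jy^{-1},\qquad L_2=-\bar Wy\partial_y-(1-\bar\omega+\bar F).
\]
The operator $\mathcal B$ is bounded. Since $\Delta_5\jy^{-1}<0$, for large $M_1$ we have $L_i\jy^{-1}\le-(1-\alpha)\jy^{-1}$ for $i=1,2$.

Conjugated by $\jy$, $L_1$ is the generator of a diffusion on $\RR^5$ with globally Lipschitz coefficients, plus a bounded potential not exceeding $\alpha-1$. So the Feynman--Kac formula defines a positive strongly continuous semigroup $e^{\tau L_1}$ on $X$. The semigroup $e^{\tau L_2}$ is given by characteristics. Thus $\|e^{\tau\mathcal L_0}\|\le e^{-(1-\alpha)\tau}$. The domain of $\mathcal L_0$ contains all triples with smooth, even, compactly supported $\phi,\psi$.

\textbf{2.} Let $a$ be a continuous function tending to zero at infinity, and let $\tau>0$. By interior parabolic estimates and the Arzel\`a--Ascoli theorem, $ae^{\tau L_1}$ is compact on $X$. So is $e^{\tau L_1}a$, because the image of the unit ball is dominated by $e^{\tau L_1}(|a|\jy^{-1})\in X$. The maps $f\mapsto\bar c_{i3}n[f]$ are compact, and the third component of $\mathcal B$ has rank one. Each remaining entry of $\mathcal B$ is a multiplication by such a function $a$, acting from or into the first component.

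Hence $e^{\tau'\mathcal L_0}\mathcal Be^{\tau\mathcal L_0}$ is compact for $\tau,\tau'>0$. Apply Lemma \ref{semigroup} with $\sigma\in(0,1-\alpha)$ such that no eigenvalue has real part $-\sigma$. The eigenvalues of $\mathcal L+\sigma$ on $\Pi\cX$ have positive real parts, which gives the inner product.

\textbf{3.} The triples with smooth, even, compactly supported $\phi,\psi$ are dense, and for them $n[f]$ is constant near infinity. This constant can be removed by adding to $\psi$ a function $\Lambda^{-2}\psi_0(y/\Lambda)$ with $\psi_0\in C_{\mathrm c}^\infty(1,2)$, whose norm is $O(\Lambda^{-1})$. So the triples described in the lemma form a dense subspace. Its image under $\Pi$ is all of $\Pi\cX$, which gives $E$.
\end{proof}

\subsection{The initial data and the exterior estimates}
For $\theta\in\Pi\cX$ with $|\theta|\le1$, write $E\theta=(\phi_\theta,\psi_\theta,n_\theta)$. Let $(\tilde\rho,\tilde u)$ be the state at $t=0$ which is given in self-similar variables by
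\[
\omega=\bar\omega+T^\sigma\phi_\theta,\qquad \nu=\bar\nu+T^\sigma n[E\theta].
\]
Then $v=\bar v+T^\sigma\psi_\theta$. Take a cut-off $\zeta_1$ equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac78,1]$, and define
\begin{equation}\label{data}
u_0=\zeta_1\tilde u,\qquad \rho_0^{\gamma-1}=\zeta_1\tilde\rho^{\gamma-1}+(1-\zeta_1)(1-r^2).
\end{equation}
Near $r=1$ we have $u_0=0$ and $U_t(0,r)=\frac{2A\gamma}{\gamma-1}r-\Psi_x\in C^1$. So these data are admissible.

The corresponding solution is smooth in the interior of the star for $0\le t<\overline T$. Indeed, \eqref{ueq} is a heat equation for $\bu$ with principal part $\nu\Delta$. The transport equation \eqref{Veq} makes $V$ as regular as $(\rho,u)$, and $\nabla\nu=(\delta-1)(V-u)\bx/x$ then gains one derivative for $\rho$. Interior parabolic regularity gains one derivative for $\bu$, and this can be repeated.

By \eqref{symbol}, $\rho_0^\gamma+\rho_0u_0^2\le Cr^{-\gamma b/\alpha}$, and $\gamma b/\alpha<3$. So \eqref{energy} holds uniformly in $T$ and $\theta$. On $[\frac1{32},1]$, the functions $u_0$ and $\rho_0^{\gamma-1}$ are uniformly smooth, and $\rho_0^{\gamma-1}\sim1-r$ uniformly.

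\begin{Lemma}\label{outer}
For small $T$ and $0\le t<\min\{T,\overline T\}$,
\[
|\eta-r|+|\eta_r-1|\le CT^{1/12}\qquad\text{for }\tfrac1{16}\le r\le1 .
\]
Moreover, $\rho^{\pm1}$, $u$, $u_x$, $u_{xx}$, $V$ and $V_x$ are bounded by $C$ for $\frac14\le x\le\frac12$.
\end{Lemma}
\begin{proof}
\textbf{1.} Let $r\ge\frac1{16}$, and put $I=\int_r^1\eta\eta_r\varrho^\delta\dd\hat r$ and $J=\int_r^1\hat r^2\rho_0U\dd\hat r$. Integrating \eqref{lag} over $[r,1]$, as in \cite[Lemma 3.2]{WZZ}, gives
\begin{equation}\label{integ}
\partial_t\big(\kappa\eta^2\varrho^\delta+2\kappa I-J\big)=-A\eta^2\varrho^\gamma-2A\int_r^1\eta\eta_r\varrho^\gamma\dd\hat r+\int_r^1\hat r^2\rho_0\Psi_x\dd\hat r .
\end{equation}
The mass inside $r=\frac1{16}$ is bounded below. So \eqref{energy} and H\"older's inequality give $\eta\ge c$, and hence $\Psi_x\le C$. Since $\int_r^1\rho_0\le C\rho_0^\gamma$ and $\delta>\frac23$, we also have
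\[
|J|\le C\rho_0^{\gamma/2},\qquad I\le\Big(\int_r^1\hat r^2\rho_0\dd\hat r\Big)^\delta\Big(\int_c^\infty x^{\frac{1-2\delta}{1-\delta}}\dd x\Big)^{1-\delta}\le C\rho_0^{\gamma\delta}.
\]
Dropping the pressure terms in \eqref{integ}, we get $\eta^2\varrho^\delta\le C\rho_0^\delta$. Hence $\varrho\le C\rho_0$, $\eta_r\ge c$, and the right-hand side of \eqref{integ} is $O(\rho_0^\delta)$.

\textbf{2.} By the continuity equation and the Cauchy--Schwarz inequality,
\[
|I_t|+\|(\eta^2\varrho^\delta)_t\|_{L^1(\frac1{16},1)}\le CD_0^{1/2}.
\]
So $|I-I(0)|\le CT^{1/2}$ and, by \eqref{integ}, $\|J-J(0)\|_{L^1(\frac1{16},1)}\le CT^{1/2}$. As $J$ is bounded in $H^1$, interpolation gives $|J-J(0)|\le CT^{1/6}$. Together with Step 1,
\[
|I-I(0)|+|J-J(0)|\le C\min\{T^{1/6},\rho_0^{\gamma/2}\}\le CT^{1/12}\rho_0^\delta .
\]
Thus $\eta^2\varrho^\delta=r^2\rho_0^\delta(1+O(T^{1/12}))$, that is,
\[
\eta^{2-2/\delta}\eta_r=r^{2-2/\delta}\big(1+O(T^{1/12})\big).
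\]
By \eqref{energy}, $|\eta-r|\le CT$ at some point of $[\frac14,\frac12]$. Integrating from that point proves the first assertion.

\textbf{3.} On $\frac1{16}\le r\le\frac34$, \eqref{lag} is now a uniformly parabolic linear equation for $U$ in divergence form. Its coefficients are bounded, its initial value is uniformly smooth, and $U$ is bounded in $L^2$. We shrink the interval slightly at each of the following steps. First, $U$ is bounded \cite[Chapter III, \S8]{LSU}. By \eqref{Veq}, so is $V$, and hence so are $\varrho_r$ and $\eta_{rr}$. Lemma \ref{parabolic} then bounds $U_r$. Differentiating \eqref{Veq} in $r$ bounds $V_r$, hence $\varrho_{rr}$ and $\eta_{rrr}$. Finally, Lemma \ref{parabolic} bounds $U_{rr}$.
\end{proof}

\subsection{The interior estimates}
Let $\zeta_2(x)$ be a cut-off equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac38,\infty)$. Define
\[
f(\tau)=\big(\zeta_2\hat\phi,\ \zeta_2\hat\psi,\ \hat n|_{y=0}\big),\qquad\text{so that}\quad f(\tau_0)=T^\sigma E\theta .
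\]

\begin{Lemma}\label{inner}
Let $K\ge1$, and let $T$ be small in terms of $K$. Suppose that the solution exists on $[\tau_0,\tau_1]$ and satisfies there
\begin{equation}\label{boot}
\|f(\tau)\|\le Ke^{-\sigma\tau},\qquad |\log(Q/\bar Q)|\le1\quad\text{for }x\le\tfrac14 .
\end{equation}
Then, on the same interval and with $C$ independent of $K$,
\begin{equation}\label{improve}
|\log(Q/\bar Q)|\le CKT^\sigma\quad\text{for }x\le\tfrac38,\qquad \|\partial_\tau f-\mathcal Lf\|\le CK^2T^\sigma e^{-\sigma\tau}.
\end{equation}
\end{Lemma}
\begin{proof}
Write $\epsilon=Ke^{-\sigma\tau}$, which is small. We work in $x\le\frac12$.

\textbf{1. Bounds without derivatives.} For $\frac14\le x\le\frac12$ we have $y\sim e^{\alpha\tau}$ and $\bar\nu\sim y^2e^{-\tau}$. There Lemma \ref{outer} and \eqref{symbol} give $Q\sim\bar Q$ and
\begin{equation}\label{annulus}
|\hat\phi|+|\hat\psi|+y|\hat\phi_y|+y|\hat\psi_y|+y^2|\hat\phi_{yy}|\le Ce^{-\tau}\le C\epsilon\jy^{-1}.
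\end{equation}
So the derivative bounds below need proof only for $x\le\frac14$. On all of $x\le\frac12$,
\[
\jy(|\hat\phi|+|\hat\psi|)+\jy^{-1}|\hat n|+|\hat n_y|\le C\epsilon,\qquad \nu\sim\bar\nu,\qquad |\nu_y|+\jy(|\omega|+|v|+F+|F_y|)\le C .
\]
Since $Q$ and $Q_y$ are bounded, $|\mathfrak g|+|\mathfrak g_y|\le Ce^{-(2-b)\tau}\le Ce^{-\tau}\jy^{-3/2}$. Hence $|S_1|+|S_2|\le C\epsilon\jy^{-3/2}$.

\textbf{2. The derivative of $\hat\phi$ and the density.} Fix a point $(t',x')$, with self-similar radius $y'$, and let $\ell=\langle y'\rangle^{1-1/(2\alpha)}$. Then $\ell^2\sim\bar\nu(y')$ and $1\le\ell\le\langle y'\rangle^{1/2}$. Regard $\hat\phi$ as a radial function of $\bx\in\RR^5$. Rescale to unit size the cylinder
\[
\max\{0,t'-(T-t')\}\le t\le t',\qquad |\bx-\bx'|\le\ell(T-t')^\alpha .
\]
On it, $\jy\sim\langle y'\rangle$. Since $\partial_\tau+\alpha y\partial_y=(T-t)\partial_t$ at fixed $x$, the first equation of \eqref{pert} takes the form of Lemma \ref{parabolic}. Its diffusion coefficient is comparable to $\nu/\ell^2$ and is uniformly Lipschitz in space. Its drift has size $|H-\alpha|y/\ell\le C$. The initial value is smooth, of size $T^\sigma$, and supported in a fixed ball in $y$. We obtain
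\begin{equation}\label{grad}
\bar\nu^{1/2}|\hat\phi_y|\le C\epsilon\jy^{-1}.
\end{equation}
By \eqref{sseq},
\[
\mathrm D_\tau\log(Q/\bar Q)=(3+y\bar Q_y/\bar Q)\hat\phi+y\hat\phi_y=O(\epsilon).
\]
By Lemma \ref{outer}, a particle which visits $x\le\frac38$ stays in $x\le\frac12$. Integration along its path gives the first bound in \eqref{improve}.

\textbf{3. The derivative of $\hat\psi$.} The difference $F-\bar F$ is $\bar F$ times a smooth function of $\hat n/\bar\nu$ vanishing at $0$. So Step 1 and \eqref{grad} give $|\partial_yS_2|\le C\epsilon\jy^{-3/2}$. Differentiating the second equation of \eqref{pert}, we find that $\Xi=\jy\bar W\hat\psi_y$ satisfies
\[
\mathrm D_\tau\Xi+\Big(1-\omega+F+\frac W{\jy^2}-y\hat\phi_y-\frac{y\bar\omega_y}{\bar W}\hat\phi\Big)\Xi=O(\epsilon).
\]
Since $\sup\bar\omega<\alpha$ and $\epsilon$ is small, the coefficient is at least $1-\alpha>\sigma$. Integrating along particle paths, starting from $\tau=\tau_0$ or from $x=\frac14$, yields $|\hat\psi_y|\le C\epsilon\jy^{-1}$.

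It follows that $|\partial_yS_1|\le C\epsilon\jy^{-3/2}$, and that the drift in Step 2 is uniformly Lipschitz in space. The second part of Lemma \ref{parabolic} gives $\bar\nu|\Delta_5\hat\phi|\le C\epsilon\jy^{-1}$.

\textbf{4. The remainder.} For $x\le\frac38$, Step 2 gives $|\nu-\bar\nu|\le CKT^\sigma\bar\nu$. Also,
\[
y|H-\bar H|+y|W-\bar W|+|F-\bar F|+|c_{ij}-\bar c_{ij}|+\jy^3|c_{i3}-\bar c_{i3}|\le CKT^\sigma .
\]
Hence \eqref{pert} differs from its linearization by $O(KT^\sigma\epsilon\jy^{-1})$ and by $\mathfrak g$.

The cut-off adds two kinds of terms. Since $(\partial_\tau+\alpha y\partial_y)\zeta_2=0$, the commutators with $\zeta_2$ are $O(e^{-2\tau})$ by \eqref{annulus}, and they are supported where $y\sim e^{\alpha\tau}$. The terms $\bar c_{i3}(\zeta_2\hat n-n[f])$ are $O(\epsilon\jy^{-2})$ and vanish for $y\le\frac14e^{\alpha\tau}$. Altogether,
\[
\|\partial_\tau f-\mathcal Lf\|\le C\big(KT^\sigma\epsilon+e^{-\tau}+e^{-\alpha\tau}\epsilon\big).
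\]
As $\sigma<\frac12<\alpha$, this proves \eqref{improve}.
\end{proof}

\section{Finite-Time Implosion}\label{s6}

We prove Theorem \ref{thm-blow} in four steps.

\textbf{1. The exit time.} Let $h(\tau)=e^{\sigma\tau}\Pi f(\tau)$, so that $h(\tau_0)=\theta$. As long as \eqref{boot} holds and $|h|\le1$, Duhamel's formula and Lemmas \ref{linear} and \ref{inner} give
\[
\|f(\tau)\|\le C_1(1+K^2T^\sigma)e^{-\sigma\tau},\qquad \frac12\frac{\mathrm d}{\mathrm d\tau}|h|^2\ge c|h|^2-CK^2T^\sigma,
\]
with $C_1\ge1$ independent of $K$. Take $K=4C_1$ and then $T$ small. Both inequalities in \eqref{boot} hold strictly at $\tau_0$ and are strictly improved. So \eqref{boot} holds as long as the solution exists and $|h|\le1$. Moreover, $\frac{\mathrm d}{\mathrm d\tau}|h|^2>0$ at the first time when $|h|=1$.

Let $\tau_*(\theta)$ be the supremum of all $\tau\ge\tau_0$ such that the solution exists and $|h|<1$ on $[\tau_0,\tau)$. One of the following occurs:
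\begin{enumerate}
\item[(a)] $\tau_*=\infty$;
\item[(b)] $\tau_*<\infty$, and $\tau_*$ corresponds to $t=\overline T$;
\item[(c)] $\tau_*<\infty$, the solution exists beyond $\tau_*$, and $|h(\tau_*)|=1$.
\end{enumerate}
Suppose, for contradiction, that (c) holds for every $\theta$ in the closed unit ball.

\textbf{2. Dependence on $\theta$.} Let $\theta_j\to\theta$, and mark the corresponding solutions by the index $j$. Choose $\tau_1>\tau_*(\theta)$ within the life span of the solution for $\theta$. We claim that
\begin{equation}\label{cont}
\sup\big\{\|f^j(\tau)-f(\tau)\|:\ \tau_0\le\tau\le\min\{\tau_*(\theta_j),\tau_1\}\big\}\to0 .
\end{equation}
On these intervals, \eqref{boot} bounds the densities above and below in $x\le\frac14$, uniformly in $j$. By the formula for $\varrho$ and Lemma \ref{outer}, $\sD_r\eta^j=(\eta^j_r,\eta^j/r)$ stays in a compact subset of $(0,\infty)^2$.

Testing \eqref{lag} with a function $\varphi$ gives
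\[
\int_0^1r^2\Big(\rho_0(U_t+\Psi_x)\varphi+\rho_0^\delta\,\mathbb A(\sD_r\eta)\sD_rU\cdot\sD_r\varphi-\rho_0^\gamma\,\mathbb B(\sD_r\eta)\cdot\sD_r\varphi\Big)\dd r=0 ,
\]
where the matrix $\mathbb A$ and the vector $\mathbb B$ are smooth on $(0,\infty)^2$. There is no boundary term because $\rho_0(1)=0$. The matrix $\mathbb A$ is positive definite, since the form $\delta X_1^2-4(1-\delta)X_1X_2+2(2\delta-1)X_2^2$ is so for $\delta>\frac23$.

Subtract the identities for $\theta_j$ and $\theta$, with $\varphi=U^j-U$. We have $\rho_0^j/\rho_0\to1$ uniformly, $\sD_rU$ is bounded, and $\int U_t^2\dd m$ is bounded. By Young's inequality and $\eta_t=U$, the quantity
\[
Y_j=\int_0^1r^2\big(\rho_0^j|U^j-U|^2+\rho_0^\delta|\sD_r(\eta^j-\eta)|^2\big)\dd r
\]
satisfies $Y_j'\le CY_j+o(1)$ and $Y_j(0)=o(1)$ as $j\to\infty$. Here $C$ may depend on $T$, $\theta$ and $\tau_1$. So $Y_j\to0$ uniformly.

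By the proof of Lemma \ref{inner}, $\omega^j$, $v^j$ and $\nu^j$ are uniformly bounded and uniformly Lipschitz in $y$ on $x\le\frac12$. The convergence $Y_j\to0$ identifies every subsequential limit, and \eqref{cont} follows from the Arzel\`a--Ascoli theorem.

\textbf{3. The topological argument.} For the parameter $\theta$, we have $|h|<1$ before $\tau_*(\theta)$ and $|h|>1$ just after it. So \eqref{cont} implies $\tau_*(\theta_j)\to\tau_*(\theta)$, and $\theta\mapsto h(\tau_*(\theta))$ is continuous. This map sends the closed unit ball of $\Pi\cX$ to the unit sphere and is the identity on the sphere. That contradicts Brouwer's theorem. (If $\Pi=0$, case (c) cannot occur at all.)

\textbf{4. Conclusion.} Therefore (a) or (b) holds for some $\theta$. In case (a), $\|f(\tau)\|\le Ke^{-\sigma\tau}$ for all $\tau\ge\tau_0$. So $\hat\phi$ and $\hat n$ tend to zero locally uniformly, which is \eqref{conv}. In particular $\rho(t,0)\to\infty$ as $t\uparrow T$, and $\overline T=T$. In case (b), $\overline T<T$. This proves the first part of the theorem.

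In case (b), the density is bounded on $[0,\overline T)$ by \eqref{boot} and Lemma \ref{outer}. When $\delta>\frac{13}{18}$, Lemma \ref{criterion} excludes this, so (a) holds. The proof of Theorem \ref{thm-blow} is complete. \qed

\appendix
\section{Some Basic Lemmas}\label{app}

The first lemma combines the interior $W^{1,2}_p$ estimate \cite{Kry} with the Schauder estimate of \cite{Bra}. Neither requires continuity of the coefficients in time. When $t_0<1$, one subtracts the initial value and extends by zero to earlier times.

\begin{Lemma}\label{parabolic}
Let $g$ be a smooth solution of $g_t=\mathsf a\Delta g+\mathsf b\cdot\nabla g+\mathsf f$ in $[-t_0,0]\times B_1\subset\RR\times\RR^d$, where $0\le t_0\le1$, $\Lambda^{-1}\le\mathsf a\le\Lambda$ and $|\nabla\mathsf a|+|\mathsf b|\le\Lambda$. Let $N_0=\sup|g|$ if $t_0=1$, and $N_0=\sup|g|+\|g(-t_0)\|_{C^3}$ otherwise. Then
\[
|\nabla g(0,0)|\le C(\Lambda,d)\big(N_0+\sup|\mathsf f|\big).
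\]
If also $|\nabla\mathsf b|\le\Lambda$, then
\[
|\nabla^2g(0,0)|\le C(\Lambda,d)\big(N_0+\sup|\mathsf f|+\sup|\nabla\mathsf f|\big).
\]
\end{Lemma}

\begin{Lemma}\label{semigroup}
Let $\mathcal L_0$ generate a strongly continuous semigroup with $\|e^{\tau\mathcal L_0}\|\le e^{-\sigma_0\tau}$. Let $\mathcal B$ be bounded, and let $e^{\tau'\mathcal L_0}\mathcal Be^{\tau\mathcal L_0}$ be compact for all $\tau,\tau'>0$. Put $\mathcal L=\mathcal L_0+\mathcal B$ and let $\sigma<\sigma_0$. Then the spectrum of $\mathcal L$ in $\{\mathrm{Re}\,\lambda\ge-\sigma\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The associated spectral projection $\Pi$ satisfies $\|e^{\tau\mathcal L}(1-\Pi)\|\le Ce^{-\sigma'\tau}$ for some $\sigma'\in(\sigma,\sigma_0)$.
\end{Lemma}
\begin{proof}
A strong integral of compact operators is compact \cite[Theorem C.7]{EN}. So every term of the Dyson--Phillips series for $e^{\tau\mathcal L}-e^{\tau\mathcal L_0}$ is compact, and the series converges in norm. Hence the essential growth bound of $e^{\tau\mathcal L}$ is at most $-\sigma_0$. The conclusion follows from \cite[\S V.3]{EN}, applied to the complexification.
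\end{proof}

\end{document}
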